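# Secondary terms and square-root cancellation for moments and ratios of quadratic $L$-functions over $\mathbb F_q[T]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We continue meromorphically the generating series of all moments and ratios of quadratic Dirichlet $L$-functions over $\mathbb F_q[T]$. For fixed large $q$, this gives the Diaconu–Twiss expansion of every moment, with terms of order $X, X^{3/4},X^{2/3},\dots$, to any prescribed length. It also gives the Ratios Conjecture with at most two numerators with a square-root error term, for denominators off the critical line, and hence the two-level density, including its Type-II terms, to the conjectured accuracy. For every odd $q$ we obtain the fourth moment with a power-saving error term.

## 1. Introduction

Fix an odd prime power $q$. Polynomials in $\mathbb F_q[T]$ are monic, $P$ denotes an irreducible, $|f|=q^{\deg f}$, and $\mathcal H_n$ is the set of squarefree polynomials of degree $n$. Put
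$$L_D(y)=\sum_f\Big(\frac Df\Big)\Big(\frac y{\sqrt q}\Big)^{\deg f},$$
so that $L_D(q^{-\eta})=L(\frac12+\eta,\chi_D)$. For $r,s\ge0$ and $x=(x_1,\dots,x_{r+s})$ define
$$M_n(x)=\sum_{D\in\mathcal H_n}\frac{L_D(x_1)\cdots L_D(x_r)}{L_D(x_{r+1})\cdots L_D(x_{r+s})},\qquad W(x_0,x)=\sum_{n\ge1}M_n(x)\,q^{-n/2}x_0^n .$$
We write $\mathbf x=(x_0,x)$. Implied constants may depend on $q,r,s$.

The moment and ratios conjectures [CFKRS, CFZ, AK] predict that $M_{2g+1}(x)$ has main term $|\mathcal H_{2g+1}|R_g(x)$, where
$$R_g(x)=\sum_{S\subset\{1,\dots,r\}}x_S^{2g}\,\mathcal A(x^S).$$
Here $x_S=\prod_{i\in S}x_i$, the point $x^S$ is obtained by inverting $x_i$ for $i\in S$, and $\mathcal A$ is the meromorphic continuation of
$$\sum_{f_1\cdots f_{r+s}=\square}\ \prod_{j>r}\mu(f_j)\prod_{P\mid f_1\cdots f_{r+s}}\frac{|P|}{|P|+1}\ \prod_i\Big(\frac{x_i}{\sqrt q}\Big)^{\deg f_i}.$$

Refining [DGH], Diaconu and Twiss [DT, Conjecture 1.2] conjectured that for $r\ge4$, $N\ge1$ and $\frac1{N+1}<\Theta<\frac1N$,
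$$\sum_{D\in\mathcal H_n}L(\tfrac12,\chi_D)^r=\sum_{m\le N}Q_m(n)\,q^{(\frac12+\frac1{2m})n}+O\big(q^{(1+\Theta)n/2}\big).\tag{1.1}$$

### Previous results

- Florea [Fl] obtained the first three moments with power-saving errors, and the three leading coefficients of the fourth. Weighted fourth moments are treated in [BD, DPP]. Diaconu [Di] found the term of order $q^{3n/4}$ in the third moment.
- Bergström–Diaconu–Petersen–Westerland [BDPW] and Miller–Patzt–Petersen–Randal-Williams [MPPRW] obtained the main term of every moment for odd $n$, with error $O(2^{(r+1)n}q^{67n/68})$. This saves a power when $q>2^{68(r+1)}$. Their method uses a uniform stable range whose slope cannot exceed $1/4$, which corresponds to the exponent $7/8$.
- Wang [Wa] extended that method to ratios, for very large $q$, with a small power saving. This gives the one-level density with any fixed support once $q$ is large enough.
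- Bui, Florea and Keating [BFK] computed the Type-0 and Type-I terms of the two-level density, and raised the problem of obtaining the Type-II terms.

To my knowledge, (1.1) was open for every $r\ge 4$ and every $q$, even for $N=1$.

### Results

Let $\mathfrak n$ be the positive nilpotent part of the Kac–Moody algebra whose Dynkin diagram is the star with centre $0$ and leaves $1,\dots,r$. The *level* of a positive root $\beta$ is $\beta_0$. Let $N_m$ be the dimension of the level $m$ part of $\mathfrak n$.

The roots of level one are $\alpha_0+\sum_{i\in S}\alpha_i$, each of multiplicity one, and they generate all positive levels. So $N_m\le2^{rm}$, and $\beta_i\le\beta_0$ whenever $\beta_0\ge1$. Put
$$\Delta(\mathbf x)=\prod_{\beta_0\ge1}(1-q\,\mathbf x^{2\beta})^{\operatorname{mult}\beta},\qquad \Lambda(x)=3^r\prod_{i=1}^r\max(1,|x_i|)\prod_{j>r}\frac1{1-|x_j|}.$$
We always assume $|x_j|<1$ for $j>r$.

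**Theorem 1.** For every odd $q$, the series $\Delta W$ extends holomorphically to $|x_0|\,\Lambda(x)<3/5$.

This domain does not depend on $q$, whereas the main term comes from poles near $|x_0|=q^{-1/2}$.

**Theorem 2.** For every odd $q$ and $r\ge1$,
$$\sum_{D\in\mathcal H_n}L(\tfrac12,\chi_D)^r=\sum_{m\ge1:\ q^{1/(2m)}\ge2\cdot3^r}Q_m(n)\,q^{(\frac12+\frac1{2m})n}+O\big((2\cdot3^r)^nq^{n/2}\big).$$
Here $Q_m$ is a polynomial of degree less than $N_m$ on each residue class modulo $2m$. In particular, (1.1) holds whenever $q\ge(2\cdot3^r)^{2N+2}$.

**Theorem 3.** Let $n=2g+1$, and let $x$ range over a compact subset of the region
$$2\Lambda(x)<\sqrt q\,\prod_{i=1}^r\min(1,|x_i|).$$
If $r\le2$, then uniformly
$$M_n(x)=|\mathcal H_n|R_g(x)+O\big((2\Lambda(x))^nq^{n/2}\big).$$
If $r\ge3$ and $|x_1|=\dots=|x_r|=1$, the same holds with an additional error $O_\varepsilon(q^{(3/4+\varepsilon)n})$.

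For $r\le 2$ the error is the conjectured $O(q^{(1/2+\varepsilon)n})$ as soon as $q^\varepsilon\ge2\Lambda(x)$. For $r=3$ the exponent $3/4$ is sharp, by [Di].

The two-level density of [BFK] is
$$I_2(N;\eta_1,\eta_2)=\frac1{|\mathcal H_{2g+1}|}\sum_{D\in\mathcal H_{2g+1}}\ \sum_{\deg f_1f_2\le N}\frac{\Lambda_{\rm vM}(f_1)\Lambda_{\rm vM}(f_2)\chi_D(f_1f_2)}{|f_1|^{1/2+\eta_1}|f_2|^{1/2+\eta_2}},$$
where $\Lambda_{\rm vM}$ is the von Mangoldt function. With $r=s=2$, put
$$\mathcal R_g(y_1,y_2)=y_1y_2\,\partial_{x_1}\partial_{x_2}R_g(x_1,x_2,y_1,y_2)\big|_{x_1=y_1,\ x_2=y_2}.$$
The summands with $|S|=0,1,2$ are the Type-0, Type-I and Type-II terms.

**Corollary 4.** Let $\kappa\ge2$ and $\sqrt q>34(\kappa+2)^2$. For $N\le\kappa(2g+1)$ and $\eta_1,\eta_2\ll1/g$,
$$I_2(N;\eta_1,\eta_2)=\frac1{2\pi i}\oint_{|u|=\frac\kappa{\kappa+2}}\frac{\mathcal R_g(uq^{-\eta_1},uq^{-\eta_2})\,du}{u^{N+1}(1-u)}+O_\kappa\bigg(\Big(\frac{34(\kappa+2)^2}{\sqrt q}\Big)^{2g+1}\bigg).$$

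For $q\ge q_0(\kappa,\varepsilon)$ this is the error $O(q^{-g+\varepsilon g})$ conjectured in [BFK].

Finally, let $\lambda_r=\limsup N_m^{1/m}\le2^r$. For $r=4$ the algebra is affine, so $N_m$ is bounded and $\lambda_4=1$.

**Theorem 5.** Let $r\ge 1$, $s=0$, and let $q>\lambda_r^2$ be odd. There is $\delta>0$ such that
$$\frac1{|\mathcal H_{2g+1}|}\sum_{D\in\mathcal H_{2g+1}}L(\tfrac12,\chi_D)^r=R_g(1,\dots,1)+O(q^{-\delta g}).$$
In particular this holds for all $q>4^r$, and **for the fourth moment it holds for every odd $q$**.

**What is not proved.** The number of terms we obtain in (1.1) is limited by the size of $q$. Denominators must stay a fixed distance from the critical line. For $m\ge2$ the $Q_m$ are obtained as residues. We do not prove that they are nonzero, or that only real roots contribute, as [DT] predict.

### Method

Sawin [Sa], following Diaconu–Paşol [DP], expressed the coefficients of the relevant multiple Dirichlet series by intersection complexes. These correspond to a Nichols algebra $B$ [KS, SW]. The use of shuffle algebras in arithmetic statistics goes back to [ETW].

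We enlarge $B$ to an algebra $U$ by adjoining divided powers. This is a form of Lusztig's quantum Frobenius [Lu, Ch. 35], whose sheaf-theoretic version was studied by Gaitsgory [Ga]. The proof rests on two observations.

1. Passing from $B$ to $U$ multiplies the Dirichlet series by a product of factors $1-q\mathbf x^{2\beta}$ (§4).
2. The braiding consists of signs, so it disappears modulo $2$. The dual of $U$ then becomes a polynomial ring, and this forces the cohomology of $U$ to be very small (§2).

A sieve as in [Di] then recovers the sum over squarefree $D$.

## 2. Three bialgebras

Let $I=\{0,\dots,r+s\}$, let $\alpha_i$ be the standard basis of $\mathbb N^I$, and put $|\gamma|=\sum\gamma_i$. Define
$$c_{ii}=-1\quad(0\le i\le r),\qquad c_{0i}=-1\quad(i\ne0),\qquad c_{ij}=1\quad\text{otherwise}.$$
These signs define a braiding on $\mathbb N^I$-graded modules.

The shuffle bialgebra $\mathrm{Sh}_{\mathbb Z}$ has the words in $I$ as a basis. Its coproduct is deconcatenation. The product of two words is the sum of their shuffles, with a factor $c_{ij}$ whenever a letter $j$ of the second word moves to the left of a letter $i$ of the first.

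Let $U_{\mathbb Z}$ be the subring generated by all constant words $(i\,i\cdots i)$. It is a sub-bialgebra. Put $U=U_{\mathbb Z}\otimes\mathbb Q$, and let $B\subset U$ be the subalgebra generated by the letters $v_i=(i)$. This is the Nichols algebra. Constant words multiply by Gaussian binomial coefficients at $c_{ii}$. Hence $U$ is generated by the $v_i$ together with $e_i=(ii)$ for $i\le r$.

For a connected graded bialgebra $A$ with graded dual $A^*$, write
$$H_A(\mathbf x)=\sum_\gamma\dim A_\gamma\,\mathbf x^\gamma,\qquad b^j_\gamma(A)=\dim\operatorname{Tor}_j^{A^*}(\mathbb Q,\mathbb Q)_\gamma .$$
The bar complex gives $\sum(-1)^jb^j_\gamma(A)\mathbf x^\gamma=1/H_A$. We abbreviate $H=H_U$.

We use Feigin's homomorphisms. Let $\Gamma_i$ be the coalgebra spanned by the constant words in $i$. Its dual is a polynomial ring in one variable. The multiplication maps
$$\Gamma_{i_1}\otimes\dots\otimes\Gamma_{i_k}\longrightarrow U_{\mathbb Z}\tag{2.1}$$
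are coalgebra maps and are jointly surjective. The algebra $U^*$ is a quotient of the free algebra $\mathrm{Sh}^*$ on generators $\xi_i$. The transposes of (2.1) are jointly injective ring homomorphisms
$$\xi_i\longmapsto\sum_{a:\,i_a=i}t_a,\qquad\text{where } t_bt_a=c_{i_ai_b}t_at_b\ \ (a<b).$$

**Lemma 2.1.** In $U^*$ the elements $\xi_i^2$ with $i\le r$ are central, and the $\xi_i$ with $i\ne0$ commute. Coefficientwise,
$$H(\mathbf x)\le\prod_{i\ne0}\frac1{1-x_i}\cdot\Big(1-x_0\prod_{i=1}^r(1+x_i)\prod_{j>r}\frac1{1-x_j}\Big)^{-1}.\tag{2.2}$$
If $s=0$, then also $H(\mathbf x)\le\prod_{\beta>0}(1-\mathbf x^\beta)^{-\operatorname{mult}\beta}$.

*Proof.* For $i\le r$ the $t_a$ of colour $i$ anticommute. So $\xi_i^2$ maps to $\sum t_a^2$, which is central. Variables of distinct nonzero colours commute. This proves the relations.

Consequently $U^*$ is spanned by the products $w_0\xi_0w_1\cdots\xi_0w_n$, where each $w_k$ is a commutative monomial in the $\xi_i$ with $i\ne0$, and $w_1,\dots,w_n$ are squarefree in $\xi_1,\dots,\xi_r$. This gives (2.2).

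If $s=0$, replace $c_{ii}$ by an indeterminate $\tau$ and $c_{0i}$ by $\tau^{-1}$ for $i\neq0$. Over $\mathbb Q(\tau)$ the constant words generate the Nichols algebra of this generic braiding. That is a cocycle twist of the positive part of the quantum group, and it has the Hilbert series of the enveloping algebra of $\mathfrak n$ ([Ro], [Lu, 33.1.3]). Specializing to $\tau=-1$ can only lower the rank of a family of products. ∎

**Lemma 2.2.** For real $t\ge0$, and $\mathbf x\ge0$ with $H(\mathbf x)<\infty$,
$$\sum_{j,\gamma}b^j_\gamma(U)\,t^j\mathbf x^\gamma\le H(\mathbf x)^t .$$
Moreover $\sum_jb^j_\gamma(B)\le\dim U_\gamma$.

*Proof.* Modulo $2$ the braiding is trivial, so $\bar U=U_{\mathbb Z}\otimes\mathbb F_2$ is an ordinary connected graded Hopf algebra. The maps (2.1) remain jointly surjective modulo $2$. Thus $\bar U^*$ embeds in a product of commutative polynomial rings, and so it is commutative and reduced.

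By Borel's theorem [MM, 7.11], a commutative connected graded Hopf algebra of finite type over $\mathbb F_2$ is a tensor product of algebras $\mathbb F_2[y]$ and $\mathbb F_2[y]/(y^{2^a})$. To apply this to $\mathbb N^I$-gradings, use a positive linear form that is injective on the degrees under consideration.

Hence $\bar U^*$ is a polynomial ring, say with $k_\beta$ generators of degree $\beta$. So $H=\prod(1-\mathbf x^\beta)^{-k_\beta}$, and the Tor series of $\bar U^*$ is $\prod(1+t\mathbf x^\beta)^{k_\beta}$. The bar complex of $U_{\mathbb Z}^*$ is finite free in each degree, so its rational Betti numbers are at most its Betti numbers modulo $2$. Since $1+ty\le(1-y)^{-t}$, the first claim follows.

The lattice $B_{\mathbb Z}=B\cap U_{\mathbb Z}$ is a sub-bialgebra and a direct summand of $U_{\mathbb Z}$. So $(B_{\mathbb Z}\otimes\mathbb F_2)^*$ is a Hopf quotient of $\bar U^*$, and it has at most $k_\beta$ Borel generators of degree $\beta$. With $Y=\mathbf x^\beta$, each contributes $1+Y$ or $(1+Y)/(1-Y^{2^a})$ to the total Tor series. Both are coefficientwise at most $1/(1-Y)$. ∎

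**Lemma 2.3.** Let $B^+$ be the augmentation ideal of $B$. Then $E=U/B^+U$ is a bialgebra, and $H_U=H_BH_E$. It is the enveloping algebra of a graded quotient $\mathfrak l$ of $\mathfrak n$, with $\mathfrak l_\beta$ placed in degree $2\beta$. Thus
$$H_E=\prod_\beta(1-\mathbf x^{2\beta})^{-d_\beta},\qquad d_\beta=\dim\mathfrak l_\beta\le\operatorname{mult}\beta,\qquad d_{\alpha_i}=1\ \ (i\le r).$$

*Proof.* Let $i\le r$ and $j\ne i$. Direct calculation gives
$$[e_i,v_i]=0,\qquad [e_i,v_j]=(c_{ij}-c_{ji})\,(iji),\qquad v_iv_jv_i=(1-c_{ij}c_{ji})\,(iji).$$
Hence $[e_i,v_j]=c_{ij}v_iv_jv_i\in B^+$, and $B^+U$ is a two-sided ideal and a coideal.

Choose a graded linear section of $U\to E$. Multiplication $B\otimes E\to U$ is onto, by induction on degree. Composing it with the coaction $U\to U\otimes E$ sends $b\otimes e$ to $b\otimes e$ plus terms of lower degree in $E$. So it is injective, and $H_U=H_BH_E$.

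The images of the $e_i$ in $E$ are nonzero, primitive, and generate $E$. They lie in degrees where the braiding is trivial. So $E$ is the enveloping algebra of the Lie algebra $\mathfrak l$ they generate [MM, 5.18]. By the Gabber–Kac theorem, it remains to check the Serre relations.

For distinct leaves $i,j$ we have $e_ie_j=e_je_i$ already in $U$. Let $i,j\le r$ be adjacent and put $\gamma=4\alpha_i+2\alpha_j$. By Lemma 2.1, $U^*_\gamma$ is spanned by $\xi_i^4\xi_j^2$, $\xi_i^2(\xi_i\xi_j)^2$ and $\xi_i^2(\xi_j\xi_i)^2$. The word $(ijij)$ has coefficient $2$ in $v_iv_jv_iv_j$, so $B_{2\alpha_i+2\alpha_j}\otimes E_{2\alpha_i}\ne0$. Therefore $\dim E_\gamma\le2$.

If $[e_i,e_j]\ne0$ in $E$, the Poincaré–Birkhoff–Witt monomials $e_i^2e_j$ and $e_i[e_i,e_j]$ account for both dimensions. In either case $[e_i,[e_i,e_j]]=0$. ∎

## 3. The associated sheaves

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $X_\gamma\cong\mathbb A^{|\gamma|}$ be the space of tuples $f=(f_i)_{i\in I}$ of monic polynomials with $\deg f_i=\gamma_i$.

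A *cluster* of $f$ is a root $a$ of $\prod f_i$, and its *degree* is $(\operatorname{ord}_af_i)_i\in\mathbb N^I$. The cluster degrees stratify $X_\gamma$. The open stratum $j:X_\gamma^\circ\to X_\gamma$ is where $\prod f_i$ is squarefree. The closed stratum, with one cluster, is a line that we call the *diagonal*. Let $\pi:\mathbb A^{|\gamma|}\to X_\gamma$ be the finite map from ordered roots.

Put
$$\Phi(f)=\prod_{i\ne0}\ \prod_{f_i(a)=0}f_0(a)\cdot\prod_{j>r}\operatorname{disc}f_j,$$
with roots counted with multiplicity. Let $\mathcal L$ be the quadratic Kummer sheaf of $\Phi$, and let $\mathcal J_\gamma=Rj_*\mathcal L[|\gamma|]$, a perverse sheaf. If $\chi$ is the quadratic character of $\mathbb F_q$, Pellet's formula gives
$$\chi(\Phi(f))=\prod_{i\ne0}\Big(\frac{f_0}{f_i}\Big)\prod_{j>r}(-1)^{\deg f_j}\mu(f_j).\tag{3.1}$$

Multiplication of coprime tuples is étale. Under it, $\mathcal J_{\gamma+\delta}$ pulls back to $\mathcal J_\gamma\boxtimes\mathcal J_\delta$ tensored with the Kummer sheaf of the unit $\Phi(fg)/\Phi(f)\Phi(g)$. A family of perverse sheaves, smooth along the strata and equipped with compatible isomorphisms of this form, is called *factorizable*.

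We use the following theorem of Kapranov and Schechtman [KS, §3.3]. For its formulation on coloured configuration spaces see [GL, §29] and [Ga, §3].

**Localization theorem.** Over $\mathbb C$, there is an equivalence $A\mapsto\mathcal F(A)$ between connected $\mathbb N^I$-graded bialgebras of finite type for our braiding and factorizable families. It has these properties.

- **(a)** Injections correspond to injections, and surjections to surjections. Also $\mathcal F(\mathrm{Sh})=\mathcal J$ and $\mathcal F(B)_\gamma=j_{!*}\mathcal L[|\gamma|]$.
- **(b)** The stalk cohomology at a tuple with cluster degrees $\delta_1,\dots,\delta_k$ is $\bigotimes_a\operatorname{Tor}^A_{-\bullet}(\mathbb C,\mathbb C)_{\delta_a}$. Pure braids of the clusters act on it by signs.
- **(c)** $\dim H^j_c(X_\gamma,\mathcal F(A))=b^j_\gamma(A)$.
- **(d)** On the subspace of tuples with all roots real, the compactly supported cohomology of $\mathcal F(A)_\gamma$ is $A_\gamma$, in degree $0$.

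Parts (c) and (d) are the Verdier duals of the descriptions of the global sections and of the sections supported on the real locus. The sign convention is that $c_{ii}=-1$ corresponds to the constant sheaf, because of the shift by $|\gamma|$.

Write $\mathcal B\subset\mathcal U\subset\mathcal J$ and $\mathcal U\twoheadrightarrow\mathcal E$ for the families attached to $B$, $U$ and $E$.

**Reduction to $\mathbb F_q$.** Let $K$ be the fraction field of the Witt vectors of $\mathbb F_q$, and identify $\bar K$ with $\mathbb C$. By the equivalence:

- $\mathcal U$ is the smallest factorizable subfamily of $\mathcal J$ that equals $\mathcal J$ in the degrees $\alpha_i$ and $2\alpha_i$;
- $\mathcal E$ is the largest factorizable quotient of $\mathcal U$ that vanishes in the degrees $\alpha_i$.

Both descriptions are invariant under $\operatorname{Gal}(\bar K/K)$.

Let $\Psi$ be the nearby cycles functor. It is exact on perverse sheaves, and it commutes with duality, exterior products, smooth pullback and proper pushforward [Il, §4].

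Let $\Sigma\subset\mathbb A^1(\bar K)$ be a finite set of integral points with distinct reductions. Stratify $(\mathbb P^1)^{|\gamma|}$ by the coincidences among the coordinates and the points of $\Sigma\cup\{\infty\}$. Call a complex $\mathcal F$ on $X_{\gamma,\bar K}$ *good* if, on each stratum, the cohomology sheaves of $\pi^*\mathcal F$ are sums of rank one local systems of order at most $2$. By (b), our sheaves are good.

**Lemma 3.1.** On good complexes, $\Psi$ commutes with restriction to strata and with extension by zero from them. It preserves the dimensions of stalk cohomology and of compactly supported cohomology.

*Proof.* The complex $\mathcal F$ is a direct summand of $\pi_*\pi^*\mathcal F$, so we may work on $(\mathbb P^1)^{|\gamma|}$. By dévissage it suffices to treat the extension by zero of a local system of order at most $2$ on one stratum.

Such a system is the Kummer sheaf of a product of functions $t_a-t_b$ and $t_a-z$ with $z\in\Sigma$. It therefore extends over the valuation ring, and it is tame because $q$ is odd. Blowing up the coincidence loci gives a smooth proper model of the stratum, mapping to $(\mathbb P^1)^{|\gamma|}$, whose boundary has relative normal crossings. On this model $\Psi$ commutes with extension by zero [SGA7, XIII 2.1.11]. Now apply proper base change. ∎

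By the lemma and duality, $\Psi\mathcal J=\mathcal J$. By exactness, $\Psi\mathcal B$ is the intersection complex. The subquotients $\Psi\mathcal U$ and $\Psi\mathcal E$ of $\mathcal J$ are factorizable and Frobenius stable, so they descend to $\mathbb F_q$ [BBD, 5.1.2]. We keep the names $\mathcal B,\mathcal U,\mathcal E$ for these families over $\mathbb F_q$.

## 4. The trace identity

For $\mathcal F\in\{\mathcal B,\mathcal U,\mathcal E\}$ and a tuple $f$ of degree $\gamma$ over a finite extension $k$ of $\mathbb F_q$, put
$$t_{\mathcal F}(f)=(-1)^{|\gamma|}\operatorname{tr}(\mathrm{Frob}\mid\mathcal F_f).$$
Write $P^\delta=(P^{\delta_i})_i$, factor $f=\prod P^{\delta_P}$, and let $a_P$ be a root of $P$. Then
$$t_{\mathcal F}(f)=\sigma(f)\prod_Pt_{\mathcal F}\big((T-a_P)^{\delta_P}\big),\tag{4.1}$$
where the $P$-th factor is computed over $k(a_P)$. The sign $\sigma(f)$ is obtained by writing $\Phi(f)$ as a product of differences of roots, omitting the zero factors, and applying the quadratic character.

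Indeed, factorization expresses the stalk of $\mathcal F[-|\gamma|]$ as the tensor product of the stalks at the clusters and a Kummer line, which contributes $\sigma(f)$. Frobenius permutes the clusters over $P$ cyclically. Its alternating trace on their tensor product is that of $\mathrm{Frob}^{\deg P}$ on one factor.

Grouping pairs of roots into Galois orbits shows that $\sigma(fg^2)=\sigma(f)$. For coprime tuples, (4.1) gives
$$t_{\mathcal F}(fg)=t_{\mathcal F}(f)\,t_{\mathcal F}(g)\prod_{i\ne0}\Big(\frac{f_0}{g_i}\Big)\Big(\frac{g_0}{f_i}\Big).\tag{4.2}$$

We next build a comparison family. On the space of monic polynomials of degree $e$, let $\mathcal M_e$ be the sign-isotypic part of $\pi_*\overline{\mathbb Q}_\ell[e]$. It is pure and perverse, with trace function $\mu$.

Choose a homogeneous basis $\{b\}$ of $\mathfrak l$, with $b\in\mathfrak l_{\beta(b)}$. For each finitely supported family of integers $e_b\ge0$, push forward $\boxtimes_b\mathcal M_{e_b}(-e_b|\beta(b)|)$ along the finite map $(g_b)\mapsto\prod_bg_b^{2\beta(b)}$. Let $\mathcal N$ be the direct sum of these sheaves. Its trace function $\nu$ is multiplicative and supported on squares, and
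$$\sum_\delta\nu(P^\delta)\Big(\frac{\mathbf x}{\sqrt q}\Big)^{\delta\deg P}=\Delta_P(\mathbf x):=\prod_\beta(1-\mathbf x^{2\beta\deg P})^{d_\beta}.$$

Let $\mathcal B*\mathcal N$ be the pushforward of $\mathcal B\boxtimes\mathcal N$ under multiplication of tuples. In each degree it is a direct sum of pure perverse sheaves. Its function $t$ is the Dirichlet convolution $t_{\mathcal B}*\nu$.

**Proposition 4.1.** The perverse sheaves $\mathcal U_\gamma$ and $(\mathcal B*\mathcal N)_\gamma$ have the same simple constituents over $\mathbb F_q$. In particular $t_{\mathcal U}=t_{\mathcal B}*\nu$.

*Proof.* We prove this together with the same statement for $\mathcal E_\gamma$ and $\mathcal N_\gamma$, by induction on $|\gamma|$. Having the same constituents is equivalent to having the same trace functions over all finite extensions [La, 1.1.2]. The cases $|\gamma|\le1$ are clear, so let $|\gamma|\ge2$.

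*Off the diagonal.* The functions $\nu$ and $t_{\mathcal B}*\nu$ also satisfy (4.1), because $\sigma(fg^2)=\sigma(f)$. Off the diagonal, every cluster has degree smaller than $\gamma$. By induction the trace functions agree there, and hence so do the constituents not supported on the diagonal.

*The number of diagonal constituents.* All constituents are equivariant under translation of $T$. So those on the diagonal are geometrically constant of rank one, with Euler characteristic $-1$.

The compactly supported Euler characteristic of $\mathcal M_e$ is $1,-1,0,0,\dots$ for $e=0,1,2,3,\dots$. Thus the Euler characteristics of $\mathcal N$ and of $\mathcal B*\mathcal N$ have generating series $1/H_E$ and $1/(H_BH_E)$. By (c) and Lemma 2.3, these are also the series for $\mathcal E$ and $\mathcal U$. So the numbers of diagonal constituents agree.

By construction, $\mathcal N_\gamma$ and $(\mathcal B*\mathcal N)_\gamma$ have no diagonal constituents unless $\gamma=2\beta$. In that case each has $d_\beta$ copies of $\overline{\mathbb Q}_\ell[1](-|\beta|)$. Since $\mathcal E$ is a quotient of $\mathcal U$, it remains to show that every diagonal constituent of $\mathcal E_{2\beta}$ has this form.

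*Frobenius on the diagonal constituents.* By (b), $\mathcal E_{2\beta}$ is supported on the squares, which form a copy of $X_\beta$. Work first over $\mathbb C$. On a stratum with $k$ clusters, the stalk in degree $-k$ is a tensor product of groups $\operatorname{Tor}_1^E$. As $E$ is generated in the degrees $2\alpha_i$, this vanishes outside $X_\beta^\circ$. So $\mathcal E_{2\beta}$ has no quotient supported outside $X_\beta^\circ$. It is therefore a quotient of $j_!j^*\mathcal E_{2\beta}$. By Lemma 3.1 the same holds over $\mathbb F_q$.

For $i\le r$, the stalk of $\mathcal J_{2\alpha_i}$ at a square has trace $1-q$, and that of $\mathcal B_{2\alpha_i}$ has trace $1$. So $t_{\mathcal E}=-q$ there. By (4.1), on $X_\beta^\circ$ we have
$$t_{\mathcal E}(g^2)=q^{|\beta|}\prod_i\mu(g_i),$$
and likewise over extensions of $\mathbb F_q$.

Hence $j_!j^*\mathcal E_{2\beta}$ is a summand of $\pi_*j_!\overline{\mathbb Q}_\ell[|\beta|](-|\beta|)$, where now $j$ is the inclusion of distinct ordered roots. By inclusion–exclusion, the class of $j_!\overline{\mathbb Q}_\ell$ is an integer combination of constant sheaves on partial diagonals. Since $\pi$ is finite, only the smallest diagonal contributes constituents with one-dimensional support. These are copies of $\overline{\mathbb Q}_\ell[1](-|\beta|)$. ∎

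## 5. Twisted series

Let $h$ be squarefree, and let $\psi=(\psi_i)_{i\in I}$ be quadratic or principal characters modulo $h$. Define
$$Z_{\mathcal F}(\mathbf x;h,\psi)=\sum_{f\text{ coprime to }h}t_{\mathcal F}(f)\prod_i\psi_i(f_i)\Big(\frac{x_i}{\sqrt q}\Big)^{\deg f_i}.$$
Put $\Delta_{\mathfrak l}=\prod_P\Delta_P=\prod_\beta(1-q\mathbf x^{2\beta})^{d_\beta}$. Proposition 4.1 gives the formal identity
$$\Delta_{\mathfrak l}\,Z_{\mathcal B}(\mathbf x;h,\psi)=Z_{\mathcal U}(\mathbf x;h,\psi)\prod_{P\mid h}\Delta_P .\tag{5.1}$$
Writing $|\mathbf x|=(|x_i|)_i$, we also have $|\Delta_P(\mathbf x)|^{\pm1}\le H_E(|\mathbf x|)\le H(|\mathbf x|)$.

**Proposition 5.1.** If $H(|\mathbf x|)<\infty$, the power series $Z_{\mathcal U}(\mathbf x;h,\psi)$ converges absolutely, and
$$|Z_{\mathcal U}(\mathbf x;h,\psi)|\le H(|\mathbf x|)^{\,q+\deg h}.$$

*Proof.* Let $V^j_\gamma$ be $H^j_c$ of the locus in $X_\gamma$ coprime to $h$, with coefficients in $\mathcal U_\gamma$ tensored with the Kummer sheaf of $\psi$. By the trace formula, the coefficient of $\mathbf x^\gamma$ is
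$$\pm q^{-|\gamma|/2}\sum_j(-1)^j\operatorname{tr}(\mathrm{Frob}\mid V^j_\gamma).$$

*Eigenvalues.* We claim that the eigenvalues on $V^j_\gamma$ have modulus at most $q^{|\gamma|/2+j}$. Each of them occurs in the twisted $H^j_c$ of a constituent of $\mathcal U_\gamma$. The sheaf $(\mathcal B*\mathcal N)_\gamma$ has the same constituents and is geometrically semisimple [BBD, 5.3.8]. So it suffices to prove the claim for $\mathcal B*\mathcal N$. By the Künneth formula we may treat its factors separately.

For $\mathcal B_\delta$, Deligne's theorem [De] gives the bound $q^{(|\delta|+j)/2}$, and only $j\ge0$ occurs because the locus is affine.

On squares the twist is trivial. The cohomology of $\mathcal M_e$ is then the $e$-th graded symmetric power of $H^\bullet_c(\mathbb A^1\setminus\{h=0\})[1]$. The latter has eigenvalues of modulus $1$ in degree $0$ and $q$ in degree $1$. The Tate twist supplies the factor $q^{e|\beta|}$, as required. This proves the claim.

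*Dimensions.* By Lemma 3.1 we may work over $\mathbb C$, with the roots of $h$ lifted to a set $\Sigma$. Draw disjoint open rays from the points of $\Sigma$ to infinity. This divides $\mathbb C\setminus\Sigma$ into $\deg h$ rays and one open $2$-cell.

Stratify the tuples by their degrees in each cell. Each piece is a product of contractible spaces, one for each cell, so rank one twists are trivial on it. By factorization the sheaf is an exterior product there.

A parametrization of the $2$-cell by $\mathbb C$ is isotopic, through embeddings, to the identity. A parametrization of a ray is isotopic to the inclusion of $\mathbb R$. These isotopies preserve cluster degrees, so (c) and (d) compute the cohomology of the factors. By excision and Lemma 2.2, for $t\ge0$,
$$\sum_{j,\gamma}\dim V^j_\gamma\;t^j|\mathbf x|^\gamma\le H(|\mathbf x|)^t\,H(|\mathbf x|)^{\deg h}.$$
Take $t=q$. ∎

## 6. The sieve, and the proof of Theorem 1

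**Lemma 6.1.**

1. If $f_0$ is squarefree, then $t_{\mathcal B}(f)=\chi(\Phi(f))$.
2. If $d=\deg P$ and $0\le x_i\le1$ for all $i$, then
$$\sum_{\delta_0\ge2}|t_{\mathcal B}(P^\delta)|\,|P|^{-|\delta|/2}\,\mathbf x^{d\delta}\le|P|^{-1}x_0^{2d-2}H(\mathbf x).$$

*Proof.* (1) Where $\Phi\ne0$, the sheaf $\mathcal L$ is lisse and the claim is clear. So by (4.1) it suffices to show that the stalk vanishes at any single cluster with $\delta_0\le1$ and $\Phi=0$.

If $\delta_0=0$, then $\mathcal B_\delta$ is an exterior product of constant sheaves and the sheaves $\mathcal M_{\delta_j}$ with $j>r$. The latter vanish where the discriminant does.

If $\delta_0=1$, translate the root of $f_0$ to $0$. Geometrically, $\mathcal B_\delta$ is then the exterior product of the intermediate extensions of the Kummer sheaves of $f_i(0)$ for $1\le i\le r$, and of $f_j(0)\operatorname{disc}f_j$ for $j>r$. The first kind vanishes on $f_i(0)=0$. The second is the sign-isotypic part, for the hyperoctahedral group, of the pushforward of the constant sheaf under $(b_k)\mapsto\prod(T-b_k^2)$. It therefore vanishes on $f_j(0)\operatorname{disc}f_j=0$.

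(2) The intersection complex $\mathcal B_\delta$ is pure of weight $|\delta|$, and its stalks on the diagonal lie in degrees at most $-2$. So their eigenvalues have modulus at most $|P|^{|\delta|/2-1}$. By (b), self-duality and Lemma 2.2, the total dimension of such a stalk is at most $\dim U_\delta$. Finally, $\mathbf x^{d\delta}\le x_0^{2d-2}\mathbf x^\delta$. ∎

Let $Z^\flat$ be the part of the untwisted series $Z_{\mathcal B}$ in which $f_0$ is squarefree. By Lemma 6.1 and (3.1), changing the sign of $x_j$ for each $j>r$ turns $Z^\flat$ into
$$W(\mathbf x)+\frac{\prod_{j>r}(1-\sqrt q\,x_j)}{\prod_{i=1}^r(1-\sqrt q\,x_i)}.\tag{6.1}$$

Detect squarefree $f_0$ by $\sum_{h^2\mid f_0}\mu(h)$, and split off the part $g$ of $f$ supported on the primes dividing $h$. By (4.2), quadratic reciprocity and (5.1),
$$\Delta_{\mathfrak l}Z^\flat=\sum_h\mu(h)\prod_{P\mid h}\Delta_P\sum_{\substack{g_i\mid h^\infty\\h^2\mid g_0}}t_{\mathcal B}(g)\Big(\frac{\mathbf x}{\sqrt q}\Big)^{\deg g}Z_{\mathcal U}(\pm\mathbf x;h,\psi_g).\tag{6.2}$$
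The characters $\psi_g$, and the signs of the individual variables, depend on $g$.

**Lemma 6.2.** Let $\boldsymbol\rho\in(0,1)^I$ with $H(\boldsymbol\rho)<\infty$ and $\rho_i\ne q^{-1/2}$ for $1\le i\le r$. Suppose that
$$Z_{\mathcal U}(\mathbf x;h,\psi)\ll C^{\deg h}$$
on the polydisc $|x_i|\le\rho_i$, uniformly in $h$ and $\psi$, where $C\rho_0^2<1$. Let $\Delta_+$ be the product of the factors of $\Delta_{\mathfrak l}$ of positive level. Then $\Delta_+W$ is holomorphic where
$$|x_0|\prod_{i=1}^r\max(1,|x_i|/\rho_i)<\rho_0,\qquad|x_j|<\rho_j\quad(j>r).$$

*Proof.* By Lemma 6.1, the sum (6.2) is majorized on the polydisc by a constant times
$$\prod_P\Big(1+O\big(|P|^{-1}(C\rho_0^2)^{\deg P}\big)\Big)<\infty.$$
Now $\Delta_{\mathfrak l}=\Delta_+\prod_{i=1}^r(1-qx_i^2)$, and $\Delta_+$ is bounded on the polydisc. By (6.1) and Cauchy's inequality, the coefficient of $x_0^n$ in $\Delta_+W$ is $O(\rho_0^{-n})$ when $|x_i|=\rho_i$ for $1\le i\le r$ and $|x_j|\le\rho_j$ for $j>r$.

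This coefficient is a polynomial of degree at most $n$ in each of $x_1,\dots,x_r$, because $\deg L_D<\deg D$ and $\beta_i\le\beta_0$. By the maximum principle it is
$$O\Big(\rho_0^{-n}\prod_{i=1}^r\max(1,|x_i|/\rho_i)^n\Big)$$
for all $x_1,\dots,x_r$. ∎

**Proof of Theorem 1.** Choose $\rho_j<1$ for $j>r$, and put $Y=\prod_{j>r}(1-\rho_j)^{-1}$. Take $\rho_1=\dots=\rho_r=\frac12$ and $\rho_0=c\,(2/3)^r/Y$ with $c<3/5$. By (2.2),
$$H(\boldsymbol\rho)\le\frac{2^rY}{1-c},\qquad\rho_0^2H(\boldsymbol\rho)\le\frac{c^2}{1-c}<1.$$
By Proposition 5.1, Lemma 6.2 applies with $C=H(\boldsymbol\rho)$. Varying $c$ and the $\rho_j$ shows that $\Delta_+W$ is holomorphic for $|x_0|\Lambda(x)<3/5$.

The product $\Delta$ converges absolutely there, since $N_m\le2^{rm}$. As $d_\beta\le\operatorname{mult}\beta$, the quotient $\Delta/\Delta_+$ is holomorphic. ∎

## 7. Asymptotic formulas

**Proof of Theorem 2.** At $x=(1,\dots,1)$ we have $\Lambda=3^r$ and $\Delta=\prod_m(1-qx_0^{2m})^{N_m}$. In the formula
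$$M_n=\frac{q^{n/2}}{2\pi i}\oint W\,\frac{dx_0}{x_0^{n+1}},\tag{7.1}$$
enlarge the contour to a circle of radius slightly greater than $1/(2\cdot3^r)$. The poles crossed satisfy $x_0^{2m}=1/q$ with $q^{1/(2m)}\ge2\cdot3^r$, and have order at most $N_m$. Their residues give the stated terms, and the new contour gives the error.

If $q\ge(2\cdot3^r)^{2N+2}$, this error and the terms with $m>N$ are $O(q^{(1+\Theta)n/2})$. This proves (1.1). ∎

**Proof of Theorem 3.** Use (7.1) with $W^-$, the part of $W$ that is odd in $x_0$. For generic $x$, the level one poles $x_0=\pm q^{-1/2}/x_S$ are at most simple. They contribute $|\mathcal H_{2g+1}|\,x_S^{2g}\mathcal A_S(x)$ to $M_{2g+1}(x)$, for certain meromorphic functions $\mathcal A_S$. By Theorem 1, $\mathcal A_\emptyset$ is meromorphic on the connected domain $\Lambda(x)<\frac35\sqrt q$, which contains $0$.

Near $x=0$ the poles with $S=\emptyset$ are the closest to the origin. Hence
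$$\mathcal A_\emptyset(x)=\lim_{g\to\infty}M_{2g+1}(x)/|\mathcal H_{2g+1}|.$$
The average of $\chi_D(f)$ tends to $\prod_{P\mid f}|P|/(|P|+1)$ if $f$ is a square, and to $0$ otherwise. Dominated convergence gives $\mathcal A_\emptyset=\mathcal A$.

The functional equation $L_D(y)=y^{2g}L_D(1/y)$ gives
$$W^-(x_0,x)=x_S^{-1}W^-(x_0x_S,x^S).$$
Since $\Lambda(x^S)=\Lambda(x)/|x_S|<\sqrt q/2$, we obtain $\mathcal A_S(x)=\mathcal A(x^S)$. So the level one poles contribute $|\mathcal H_{2g+1}|R_g(x)$. This contribution is a contour integral, so it is holomorphic in $x$, and the identity extends to nongeneric $x$.

By hypothesis, all these poles lie inside the circle $|x_0|=1/(2\Lambda(x))$. If $r\le2$ there are no roots of higher level, and moving the contour to this circle proves the claim.

If $|x_1|=\dots=|x_r|=1$, all other poles have $|x_0|\ge q^{-1/4}$. In that case use the radius $\min(1/(2\Lambda(x)),q^{-1/4-\varepsilon})$, with $\varepsilon$ small. ∎

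**Proof of Corollary 4.** Put $\rho=\kappa/(\kappa+2)$ and $y_i=uq^{-\eta_i}$, where $|u|=\rho$. By Perron's formula, $I_2$ equals the stated integral with $\mathcal R_g$ replaced by the average of
$$y_1y_2\,\frac{L_D'}{L_D}(y_1)\,\frac{L_D'}{L_D}(y_2).$$
At $x=(y_1,y_2,y_1,y_2)$ we have $2\Lambda=\frac92(\kappa+2)^2(1+O(1/g))$. Also $\rho^{-2}\le\rho^{-\kappa}\le e^2$ and $\frac92e^2<34$. So for large $g$, Theorem 3 applies near these points.

Differentiate in $x_1$ and $x_2$ by Cauchy's formula on small fixed circles, on which $\Lambda$ does not change. With $n=2g+1$, the resulting error in $I_2$ is
$$O\Big(\rho^{-N}\big(\tfrac92(\kappa+2)^2\big)^nq^{-n/2}\Big).$$
Since $\rho^{-N}\le e^{2n}$, the corollary follows. ∎

## 8. Small fields: proof of Theorem 5

Here $s=0$. We interpolate between Proposition 5.1 and the Lindelöf bound.

Fix $b$ with $q^{-1/2}<b<1$ and $b\lambda_r<1$. Let $\rho<1$ be close to $1$. By the last part of Lemma 2.1,
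$$H(b,\rho,\dots,\rho)\le G:=(1-\rho)^{-r}\prod_{m\ge1}(1-b^m)^{-N_m}<\infty.$$
From now on assume $|x_i|\le\rho$ for $i\ge1$. Proposition 5.1 gives
$$Z_{\mathcal U}(\mathbf x;h,\psi)\ll G^{\deg h}\qquad(|x_0|\le b).\tag{8.1}$$

Next we show that for $a<q^{-1/2}$ and $\varepsilon>0$,
$$Z_{\mathcal U}(\mathbf x;h,\psi)\ll_{a,\rho,\varepsilon}|h|^\varepsilon\qquad(|x_0|\le a).\tag{8.2}$$
In the series $Z_{\mathcal B}$, let $h'$ be the product of the primes whose square divides $f_0$. Write $f=gf'$, where $g$ is supported on the primes dividing $h'$ and $f'$ is coprime to $hh'$. Then $D=f_0'$ is squarefree.

By (4.2) and Lemma 6.1(1), the sum over each $f_i'$ with $i\ge1$ is the $L$-function of a quadratic or principal character modulo $Dhh'$, evaluated at $\pm x_i$. After multiplication by $1-qx_i^2$, it is holomorphic and $O(|Dhh'|^{\varepsilon/r})$. This is the Lindelöf bound, a consequence of Weil's theorem.

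For small $\varepsilon$, the sum over $D$ converges because $a<q^{-1/2}$, and the sum over $h'$ and $g$ converges by Lemma 6.1(2). Thus $\Delta_{\mathfrak l}Z_{\mathcal B}\ll|h|^\varepsilon$. Since $\prod_{P\mid h}|\Delta_P|^{-1}\ll|h|^\varepsilon$, identity (5.1) gives (8.2).

Define $\theta\in(0,1)$ by $G^\theta=1/b$, and put $\rho_0=a^{1-\theta}b^\theta$. Hadamard's three circles theorem in $x_0$, applied to (8.1) and (8.2), gives
$$Z_{\mathcal U}(\mathbf x;h,\psi)\ll(q^\varepsilon/b)^{\deg h}\qquad(|x_0|\le\rho_0).$$
For small $\varepsilon$ we have $\rho_0^2q^\varepsilon/b\le bq^\varepsilon<1$. So by Lemma 6.2, $\Delta_+W$ is holomorphic for
$$|x_0|\prod_{i=1}^r\max(1,|x_i|)<\rho_0\rho^r.$$
The product $\Delta_+$ converges there, because $\rho_0\le b$.

As $a\to q^{-1/2}$, the radius $\rho_0\rho^r$ tends to $q^{-1/2}(b\sqrt q)^\theta\rho^r$. As $\rho\to1$, we have
$$\theta\asymp\frac1{\log\frac1{1-\rho}},\qquad\log\frac1\rho\sim1-\rho=o(\theta).$$
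We can therefore choose $\rho$, and then $a$, so that $\rho_0\rho^r>q^{-1/2}$.

Hence, for $x$ in a neighbourhood of the closed unit polydisc, $W$ continues meromorphically to a disc $|x_0|<q^{-1/2+\delta}$ in which only level one poles occur. The proof of Theorem 3 identifies their contribution near $x=(1,\dots,1)$ as $|\mathcal H_{2g+1}|R_g(x)$. Moving the contour in (7.1) to $|x_0|=q^{-1/2+\delta/2}$ completes the proof. ∎
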